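# TRANSIENCE OF NEGATIVELY EDGE-REINFORCED RANDOM WALK AND DELOCALIZATION OF THE LORENTZ MIRROR MODEL IN HIGH DIMENSIONS

Claude

*Autonomous unpublished manuscript*

We study linearly edge-reinforced random walk on $\mathbb Z^d$ with negative increment: every edge starts with weight $k$ and loses one unit at each crossing. In all sufficiently high dimensions, and for every $k$, the walk escapes to infinity with high probability, and on this event it converges to Brownian motion. The same holds for the light ray of the Lorentz mirror model, at small mirror density and at full density. This proves the delocalization conjecture for the mirror model in high dimensions.

**1. Introduction.** Pemantle [14] considers a walk in which each edge has initial weight $1$ and gains $\Delta$ at every crossing. He records the question of Diaconis whether this walk is recurrent on $\mathbb Z^d$. Merkl and Rolles [13] gave the first answer on a two-dimensional graph, for large $\Delta$. For $\Delta>0$ the question has since been settled. The walk is recurrent on $\mathbb Z^2$ [18], and for $d\ge3$ it has a unique phase transition [1, 2, 15, 17].

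Linear reinforcement has a second branch, $\Delta=-1/k$, in which an edge wears out after exactly $k$ crossings. The walk is still partially exchangeable. However, it is no longer a mixture of Markov chains, so the mixing measure on which [13] and the later work rely is not available. For $k=1$ the walk follows the light rays of the Lorentz mirror model [16] with a random mirror at every vertex. Rays in the mirror model are conjectured to be finite for $d=2$, and to be infinite with positive probability for $d\ge3$ at small density; see [4]. To our knowledge, infinite rays have not been shown to exist in any dimension $d\ge2$ at any positive density.

This article answers the question of Diaconis on the negative branch, and proves the second conjecture, when $d$ is large. It says nothing about low dimensions.

*Comparison with previous work.* For the planar mirror model, see [8, Section 13.3] and [12]. The closest result is due to Elboim, Gloria and Hernández [4]. For $d\ge4$ and small density $p$, they show that the ray is diffusive and does not close up to times $p^{-M}$, for every fixed $M$. Our results require a much larger dimension, but hold for all times.

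Elboim and Sly [6] found infinite cycles in the interchange process for $d\ge5$. Elboim and Kozma [5] proved transience of weakly once-reinforced walk for $d\ge6$. We borrow from these papers the idea of times at which a walk escapes from its past, and from [5] the use of the capacity of the range. The surgery in Section 4 is modelled on the pattern arguments for self-avoiding walk in [3, 11]. What we add is a dichotomy which uses time reversal to make the induction over scales close.

*Definition of the models.* Fix $k\in\mathbb N$. The *negatively edge-reinforced random walk* $(R_t)$ starts at $0\in\mathbb Z^d$. At time $t$, an edge $f$ has the weight
$$w_t(f)=k-\#\{s<t:\{R_s,R_{s+1}\}=f\}.\tag{1.1}$$
The walk crosses an adjacent edge chosen with probability proportional to its weight. It stops when all adjacent weights vanish, which by parity can happen only at $0$. Hence it either stops at the origin or tends to infinity.

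In the *Lorentz mirror model* with density $p\in(0,1]$, each vertex of $\mathbb Z^d$ is independently a *scatterer* with probability $p$. The $2d$ half-edges at a scatterer are paired by an independent uniform perfect matching. At every other vertex, opposite half-edges are paired. The ray leaves $0$ in a uniform direction. Whenever it enters a vertex, it exits through the paired half-edge.

*Main results.* Call a process $Z$ *diffusive* if $(n^{-1/2}Z_{\lfloor nt\rfloor})_{t\ge0}$ converges in law to Brownian motion with covariance $\sigma^2\mathrm{Id}$ for some $\sigma>0$.

THEOREM 1.1 (Transience). *There are constants $d_1$ and $C$ such that for all $d\ge d_1$ and all $k\in\mathbb N$, the negatively edge-reinforced random walk tends to infinity with probability at least $1-C/d$. Conditionally on this event, it is diffusive.*

THEOREM 1.2 (Delocalization). *For every $d\ge d_1$ there is $p_0(d)>0$ such that the following holds for $p\in(0,p_0(d)]$ and for $p=1$. The ray of the Lorentz mirror model visits infinitely many vertices with probability at least $1/2$. Conditionally on this event, it is diffusive.*

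*Notation.* The coordinate vectors are $u_1,\dots,u_d$. We fix
$$\beta=300,\qquad K=1000,\qquad D=100\beta,\qquad V=\{\pm u_1,\dots,\pm u_D\},$$
and assume $d\ge D+6$. The constants $C,c>0$ are absolute unless stated otherwise.

**2. Main lemmas and global structure of the paper.** Both theorems follow from one bound on the probability that the ray is at a given vertex at a given time.

*Trails.* Replace each edge by $k$ parallel edges, so that each vertex has $\kappa=2dk$ half-edges. In the *uniform model*, these are paired by independent uniform perfect matchings. In the *mirror model*, $k=1$ and the matchings are as above. The mirror model with $p=1$ is the uniform model with $k=1$.

An *arrow* is an oriented edge. The matchings define a bijection $\tau$ which sends each arrow to its successor. Let $e_0$ be uniform among the arrows leaving $0$, independently of the matchings. For $t\in\mathbb Z$, set $e_t=\tau^te_0$, let $X_t$ be the tail of $e_t$, and put $\xi_t=X_{t+1}-X_t$. We call $X$ the *trail*, and set
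$$\zeta=\inf\{t\ge1:e_t=e_0\},\qquad\mathcal F_t=\sigma(e_0,\dots,e_{t-1}),\qquad S_t=\{X_0,\dots,X_t\}.$$

LEMMA 2.1. (a) *The arrows $e_t$, $0\le t<\zeta$, lie on distinct edges.*

(b) *The joint law of $\zeta$ and $(\xi_t)_{t\in\mathbb Z}$ is invariant under time shifts and under reversal of the trail.*

(c) *Given $\mathcal F_t$, the matchings are independent, and each is conditioned only on the pairs already used. In particular, those outside $S_t$ have their original law.*

(d) *In the uniform model, follow the trail. Whenever it closes, restart it along a uniformly chosen unused arrow at $0$, if there is one. The resulting process has the law of $(R_t)$.*

PROOF. If $\tau^ne$ were the reverse of $e$, then halfway between them some half-edge would be paired with itself, or some arrow would equal its reverse. This proves (a). Part (b) holds because $\tau$ and reversal are bijections of the arrows and the matchings are translation invariant. Part (c) follows from independence. By (c), every step of the process in (d) is uniform among the unused half-edges at the current vertex, which is the rule (1.1). $\square$

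We refer to the last sentence of (c) as *freshness*. The quantity to be estimated is
$$A(n)=\max_xP[X_n=x,\ \zeta\ge n].\tag{2.1}$$
Note that $P[\zeta=n]\le A(n)$.

*Marks.* Call $t$ an *$\ell$-mark* if $\xi_t\in V$ and
$$X_{s'}-X_s-\xi_t\notin V\qquad\text{for all }t-\ell\le s\le t<s'\le t+\ell.\tag{2.2}$$
This says that the $\ell$ steps before and after the mark stay disjoint when $\xi_t$ is replaced by any element of $V$. The existence of an $\ell$-mark implies $\zeta>\ell$. Let $\pi(\ell)$ be the probability that $0$ is an $\ell$-mark. For $\ell'\le\ell$,
$$\pi(\ell)\ge\pi(\ell')-C\sum_{\ell'<n\le2\ell}nA(n).\tag{2.3}$$
Indeed, suppose that $0$ is an $\ell'$-mark but not an $\ell$-mark. Then either $\ell'<\zeta\le2\ell$, or $\zeta>2\ell$ and $X_{s+n}-X_s\in V+V$ for some $n\in(\ell',2\ell]$ and $-n<s\le0$.

ASSUMPTION 2.2. *There is $\eta\in(0,1/\kappa]$ with the following properties.*

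(a) *Given any pairs at a vertex, two given unpaired half-edges there are matched with conditional probability at least $\eta$.*

(b) *$A(n)\le n^{-\beta}$ for $\eta^{-2}\le n\le\eta^{-K}$.*

(c) *$\pi(\lceil\eta^{-2}\rceil)\ge\eta^9$.*

LEMMA 2.3 (Main lemma, abstract version). *Suppose that Assumption 2.2 holds with $\eta$ smaller than an absolute constant. Then $A(n)\le n^{-\beta}$ for all $n\ge\eta^{-2}$, and $\pi(\ell)\ge\eta^{10}$ for all $\ell$.*

LEMMA 2.4 (Main lemma, concrete version). *Let $d$ exceed an absolute constant.*

(a) *For every $k$, the uniform model satisfies Assumption 2.2 with $\eta=1/\kappa$, and $P[\zeta\le\eta^{-2}]\le C/d$.*

(b) *For $p$ small depending on $d$, the mirror model satisfies Assumption 2.2 with $\eta=p/(2d-1)!!$. Moreover, $P[\zeta\le\eta^{-2}]\to0$ as $p\to0$.*

*Organization.* Section 3 shows that the trail has many chances to escape from its past. Section 4 shows that a stretch with many marks and no distant self-approaches has a widely spread endpoint. Section 5 combines these facts to prove Lemma 2.3. Lemma 2.4 is proved in Section 6, and the theorems in Section 7.

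*Results used from other papers.* Apart from standard bounds for simple random walk, we use two limit theorems, both only in Section 7. Let $(\xi_t)$ be a bounded stationary ergodic sequence with partial sums $X_n$.

- If $\sup_n\|E[X_n\mid\xi_s,s<0]\|_2<\infty$, then $\xi_t=\mu_t+g_t-g_{t+1}$, where $(\mu_t)$ is a stationary sequence of square-integrable martingale differences and $(g_t)$ is stationary and square-integrable. The invariance principle then holds with the covariance of $\mu_0$ [7], [9, Chapter 5].
- This invariance principle persists under every absolutely continuous change of the law of $(\xi_t)$ [10, 19].

**3. Escapes from the past.** In Sections 3–5 we fix $T\ge\eta^{-K}$ and suppose that
$$A(n)\le n^{-\beta}\qquad\text{for }\eta^{-2}\le n<T.\tag{3.1}$$
Since $\eta$ is small, $T$ exceeds any given absolute constant. Also $\kappa\le T$. Put $\ell=\lceil T^{0.1}\rceil$.

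Let $\mathcal P$ be a property of a time $t$ which depends only on $\xi_{t-\ell},\dots,\xi_{t+\ell-1}$ and satisfies
$$\varpi:=P[0\text{ has }\mathcal P,\ \zeta>\ell]\ge T^{-0.01}.\tag{3.2}$$
By (2.3), (3.1) and Assumption 2.2(c), we have $\pi(\ell)\ge\eta^{10}\ge T^{-0.01}$. Hence the property of being an $\ell$-mark qualifies.

Let $S$ be a finite set and $e$ an arrow with tail in $S$. We say that $e$ *escapes from $S$* if the trail started with $e$ is outside $S$ at times $1,\dots,4\ell$ and has $\mathcal P$ at some time in $[\ell,2\ell]$. This event depends only on the matchings outside $S$. For $y\in S$, set
$$q_S(y)=\eta\sum_{e\text{ leaving }y}P[e\text{ escapes from }S]\in[0,1].\tag{3.3}$$

LEMMA 3.1 (Capacity). *If $|S|\le T+1$, then $\sum_{y\in S}q_S(y)\ge\kappa|S|\,T^{-0.12}$.*

PROOF. Call an arrow with tail in $S$ *good* if its trail has period larger than $\ell$, has $\mathcal P$ at time $2\ell$, and is outside $S$ at all times in $(\ell,5\ell]$. Suppose the period exceeds $\ell$ and the last condition fails. Then it fails at a time not exceeding the period, since the trail is in $S$ when it closes. By stationarity and (3.1), the expected number of good arrows is therefore at least
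$$\kappa|S|\,(\varpi-4\ell|S|\ell^{-\beta})\ge\kappa|S|\varpi/2.$$

For a good arrow $e$, let $i\le\ell$ be the last time in $[0,\ell]$ at which its trail is in $S$. Then $\tau^ie$ escapes from $S$. Since $\tau$ is a bijection, each escaping arrow arises from at most $\ell+1$ good arrows. Hence the sum is at least $\eta\kappa|S|\varpi/(2\ell+2)$. $\square$

Call $t\ge1$ an *escape time* if $e_t$ escapes from $S_t$. This event belongs to $\mathcal F_{t+4\ell}$. Let $\rho_t$ be its conditional probability given $\mathcal F_t$.

LEMMA 3.2 (Many escapes). (a) *On $\{\zeta\ge T\}$, one has $\rho_t\ge q_{S_T}(X_t)$ for $1\le t<T$, and*
$$\sum_{1\le t<T}q_{S_T}(X_t)\ge T^{0.88}-2.\tag{3.4}$$

(b) *Let $I$ be a finite interval of times starting at $s\ge1$. Given $\mathcal F_s$, the following has probability at most $e^{-T^{0.1}}$: $\sum_{t\in I}\rho_t\ge T^{0.3}$, but $I$ does not contain $T^{0.2}/16$ escape times at mutual distances at least $4\ell$.*

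PROOF. (a) Let $S\supseteq S_t$ be fixed. An arrow which can escape from $S$ has its head outside $S_t$, so it is unused. By Assumption 2.2(a), it is chosen as $e_t$ with conditional probability at least $\eta$. By freshness, it then escapes from $S$, and hence from $S_t$, with its unconditional probability. Thus $\rho_t\ge q_S(X_t)$ for all such $S$ simultaneously, and in particular for $S=S_T$. On $\{\zeta\ge T\}$ we have $\kappa|S_T|\ge T$, so (3.4) follows from Lemma 3.1.

(b) Some residue class modulo $4\ell$ carries $\sum\rho_t\ge T^{0.2}/8$. Along a fixed class, the escape indicators $\chi_t$ form an adapted sequence with conditional means $\rho_t$. Therefore $\exp\sum((1-e^{-1})\rho_t-\chi_t)$ is a supermartingale. By Markov's inequality, the probability that $\sum\rho_t\ge T^{0.2}/8$ and $\sum\chi_t\le T^{0.2}/16$ is at most $e^{-T^{0.2}/80}$. Sum over the $4\ell$ classes. $\square$

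**4. Surgery at the marks.** From now until the end of Section 5, a mark is an $\ell$-mark, and $\mathcal P$ is the property of being a mark. Set
$$J=\lceil T^{6/D}\rceil,\qquad B=\Big\{\sum_{i\le D}z_iu_i:z_i\in\mathbb Z,\ |z_i|\le2J\Big\}.$$
Then $|B|\le T^7$. A *link* of a path $(x_t)$ is a pair of times $s<s'$ with $s'-s\ge\ell$ and $x_{s'}-x_s\in B$. We call $s$ its *early end* and $s'$ its *late end*.

LEMMA 4.1 (Spreading). *Fix $n\le T$ and a residue $r$ modulo $3\ell$. Let $\Gamma$ be the set of $n$-step paths from $0$ which have no link and have at least $T^{0.05}$ marks $t\in[\ell,n-\ell]$ with $t\equiv r$. Then, for every $y$,*
$$P[(X_0,\dots,X_n)\in\Gamma,\ X_n=y,\ \zeta\ge n]\le T^{-2\beta}.\tag{4.1}$$

PROOF. We consider only the marks in $[\ell,n-\ell]$ congruent to $r$. Declare two paths equivalent if one arises from the other by replacing the steps at these marks with arbitrary elements of $V$. Condition (2.2) involves neither the step at the mark itself nor the step at any other time congruent to $r$. Hence equivalent paths have the same marks, and this is an equivalence relation.

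Fix a class which contains some $\gamma\in\Gamma$, and let $m$ be its number of marks. The marked steps cut each member into $m+1$ pieces. Call a member *separated* if its pieces are pairwise vertex-disjoint. Every member of $\Gamma$ in the class is separated, by (2.2) and the absence of links.

All separated members have the same probability $W$. Indeed, in the uniform model, the probability of following a given path with $\zeta\ge n$ is
$$\frac1\kappa\prod_fk(k-1)\cdots(k-n_f+1)\prod_x\frac1{(\kappa-1)(\kappa-3)\cdots(\kappa-2m_x+1)}.\tag{4.2}$$
Here $n_f$ counts the crossings of the edge $f$, and $m_x$ counts the passages through $x$. For a separated member, this expression depends only on the pieces up to translation. In the mirror model, the factor of a vertex with $m_x\ge1$ is multiplied by $p$, and $1-p$ is added if all passages through it are straight. By (2.2), the two steps adjacent to a mark are not in $V$. So the path turns at both ends of a marked step, whatever its value, and the same conclusion holds.

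Now choose a member $(x_t)$ uniformly, so that the marked steps are independent and uniform on $V$. Consider times $s<s'$ with $i\ge1$ marked steps between them.

- If $s'-s<\ell$, then $x_s\ne x_{s'}$ by (2.2).
- If $s'-s\ge\ell$ and $i\le J$, then $x_{s'}-x_s$ differs from $\gamma_{s'}-\gamma_s$ by an element of $B$. It is nonzero because $\gamma$ has no link.
- If $i>J$, then $x_s=x_{s'}$ has probability at most $CJ^{-D/2}\le CT^{-3}$, by the local bound for simple random walk on $\mathbb Z^D$.

Thus at least half of the members are separated, and the class has probability at least $W|V|^m/2$. By the same local bound, at most $Cm^{-D/2}|V|^m$ members end at $y$. Summing over the classes bounds (4.1) by $2CT^{-0.05D/2}\le T^{-2\beta}$. $\square$

**5. Proof of the abstract version of the main lemma.** We show that (3.1) implies $A(T)\le T^{-\beta}$. The bound on $A$ then follows by induction from Assumption 2.2(b), and the bound on $\pi$ follows from (2.3).

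Put $L=\lfloor T^{1/2}\rfloor$. On $\{\zeta\ge T\}$, call an interval $I\subseteq[1,T)$ of $L$ consecutive times *rich* if
$$\sum_{t\in I}q_{S_T}(X_t)\ge T^{0.3}.$$
This notion is invariant under reversal of $(X_0,\dots,X_T)$, because it involves the whole range $S_T$ and not just the past.

Divide $[1,T)$ into blocks of $L$ times and a remainder of fewer than $L$ times. The blocks which are not rich contribute at most $2T^{0.8}$ to (3.4), and any block contributes at most $L$. Hence at least $T^{0.3}$ blocks are rich. Below, links refer to the path $(X_0,\dots,X_T)$. Either some rich block contains no end of a link, or every rich block contains one. The next two lemmas treat these cases.

LEMMA 5.1. *For every $x$, the probability that $X_T=x$, $\zeta\ge T$, and some rich block contains no end of a link is at most $T^{8-2\beta}$.*

PROOF. Let $[s,s+L)$ be such a block, and put
$$U=\{X_t:0\le t\le s\text{ or }s+L-1\le t\le T\}.$$
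Let $t_1$ be the last time in $[s,s+\ell]$ at which the trail is in $U$, and let $t_2$ be the next such time. No time of the block is the end of a link, and $0\in B$. Hence $s+L-1-\ell\le t_2\le s+L-1$.

By Lemma 3.2, except on an event of probability at most $Te^{-T^{0.1}}$, the block contains $T^{0.2}/16$ escape times at mutual distances at least $4\ell$. They produce distinct marks, and all but a bounded number of these lie in $[t_1+\ell,t_2-\ell]$. So at least $T^{0.05}$ of them share a residue modulo $3\ell$. The stretch $[t_1,t_2]$ is therefore a translate of a path as in Lemma 4.1. It starts and ends in $U$ and avoids $U$ in between.

Fix $s$ and the arrow by which the trail reaches $x$. We can reveal $U$ by following the trail forward from $0$ and backward from $x$ for prescribed numbers of steps. This inspects only matchings in $U$, so the matchings outside $U$ keep their law. Now apply Lemma 4.1, and sum over the first arrow of the stretch, its length, its endpoint in $U$, and the residue. Including the choices of $s$ and of the last arrow, the total is at most $CT^7T^{-2\beta}$. $\square$

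LEMMA 5.2. *The probability that $\zeta\ge T$ and every rich block contains an end of a link is at most $2T^{-2\beta}$.*

PROOF. Either half of the rich blocks contain a late end, or half of them contain an early end. Reversal exchanges early and late ends, and it preserves both richness and the law. It therefore suffices to bound by $T^{-2\beta}$ the probability of the following event. We have $\zeta\ge T$, and there are times $s_i,t_i\le T$, $1\le i\le40$, such that

- $s_i+2L\le t_i\le s_{i+1}$,
- the interval $[s_i,s_i+L)$ is rich,
- $t_i$ is the late end of a link.

Fix these times. By Lemma 3.2(a), the event implies all of the events
$$E_i=\Big\{\sum_{s_i\le t<s_i+L}\rho_t\ge T^{0.3},\ \zeta\ge t_i,\ t_i\text{ is the late end of a link}\Big\}\in\mathcal F_{t_i}.$$
We claim that
$$P[E_i\mid\mathcal F_{s_i}]\le T^{12-\beta/10}.\tag{5.1}$$

By Lemma 3.2(b), up to an error $e^{-T^{0.1}}$, there is an escape time $t\in[s_i,s_i+L)$. Fix $t$ and condition on $\mathcal F_t$. Let $t'$ be the first time after $t$ at which the trail is in $S_t$, or $t_i$ if that comes earlier. Then $t'-t\ge\ell$, and during $[t,t']$ the trail uses only matchings outside $S_t$. In either case,
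$$X_{t'}-X_r\in B\qquad\text{for some }r\text{ with }r\le t\text{ or }t<r\le t'-\ell.$$

Sum over the arrow $e_t$, over $t'$ and $r$, and over the element of $B$. If $r\le t$, we prescribe the position of a fresh trail after $t'-t$ steps. If $r>t$, we prescribe its increment over $t'-r$ steps. Both durations lie in $[\ell,T)$. By (3.1) and stationarity, the sum is at most $\kappa T^2|B|\ell^{-\beta}$. Summing over $t$ proves (5.1).

Finally, multiply the bounds (5.1) and sum over the times $s_i,t_i$. This gives $(T^{14-\beta/10})^{40}=T^{-640}\le T^{-2\beta}$. $\square$

The two lemmas yield $A(T)\le T^{8-2\beta}+2T^{-2\beta}\le T^{-\beta}$. This proves Lemma 2.3.

**6. Application to the two models.** Assumption 2.2(a) is clear in both cases. In the mirror model it holds because every matching has probability at least $\eta$. It remains to study the times up to $\eta^{-K}$.

PROOF OF LEMMA 2.4(a). Let $b_n$ be the largest $n$-step transition probability of simple random walk on $\mathbb Z^d$. Put $\theta=2K\beta$, and let $d\ge4\theta$. We have
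$$b_n\le Cd^{-1}n^{-\theta}\quad(n\ge1),\qquad b_n\le Cd^{-\theta}n^{-\theta}\quad(n\ge4\theta).\tag{6.1}$$
To see this, note that $b_n$ is nonincreasing and $b_1=1/(2d)$. Pairing opposite steps gives $b_{4\theta}\le Cd^{-2\theta}$. Summing the coordinates in $4\theta$ groups of almost equal size gives $b_n\le Cn^{-2\theta}$. The geometric mean of the last two bounds yields the second inequality in (6.1), and the first follows.

Let $h=\lfloor\sqrt\kappa\rfloor$, and let $\sigma$ be the first time at which some vertex receives its $h$th visit. Up to time $\sigma\wedge\zeta$, each lattice direction is taken with conditional probability at most $k/(\kappa-2h-1)$. Over $h$ steps, this exceeds the probability for simple random walk by a bounded factor. So, for every stopping time $t$ and every $i\ge1$,
$$P[X_{t+i}=y,\ t+i\le\sigma\wedge\zeta\mid\mathcal F_t]\le Cb_{i\wedge h}.\tag{6.2}$$

Consequently, each visit to a vertex is followed by another one by time $\sigma\wedge\zeta\wedge\kappa^K$ with conditional probability at most $C\sum_{i\le h}b_i+C\kappa^Kb_h$. This is at most $1/2$ for large $d$. Hence $P[\sigma\le\zeta\wedge\kappa^K]\le C\kappa^K2^{-h}$. Together with (6.1) and (6.2), we get for $n\le\kappa^K$
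$$A(n)\le Cd^{-1}n^{-\beta},\qquad A(n)\le Cd^{-3}n^{-\beta}\quad\text{if }n\ge4\theta.\tag{6.3}$$
This proves Assumption 2.2(b) and the bound on $\zeta$.

For Assumption 2.2(c), put $m=4\theta$. By symmetry, $P[\xi_0\in V]=D/d$ and
$$P[\xi_0\in V,\ \zeta\le2m]=(D/d)\,P[\zeta\le2m]\le Cd^{-2}.$$
On $\{\zeta>2m\}$, the law of $2m$ steps is bounded by $C$ times the law of simple random walk. For the latter, $\xi_0$ is independent of the other steps. So each of the boundedly many ways to violate (2.2) with $\xi_0\in V$ has probability at most $Cd^{-2}$. Thus $\pi(m)\ge D/d-Cd^{-2}$. By (2.3) and (6.3), $\pi(\kappa^2)\ge1/d\ge\eta^9$. $\square$

PROOF OF LEMMA 2.4(b). In this proof, constants may depend on $d$, and $p$ is small. Put $N=p^{-1/10}$, $h=\lceil N/p\rceil$ and $T_1=p^{-K-1}$. Then $h\le\eta^{-2}$ and $\eta^{-K}\le T_1$.

We reveal whether a vertex is a scatterer at its first visit. The visits to scatterers cut the trail into straight *flights*. A visit to a known scatterer is a *repeat*. A new scatterer is *special* if its coordinate along the axis of arrival equals the same coordinate of a known scatterer.

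*Step 1: Repeats are rare.* Up to time $\zeta$, the number of repeats is at most $d$ times the number of special scatterers. To see this, fix an axis-parallel line, and group its known scatterers into clusters joined by traversed edges. Apart from the first cluster, a new cluster can be created only by a special scatterer. Every repeat reached along the line merges two clusters. Each scatterer lies on $d$ lines, which proves the claim. For the same reason, the trail cannot close before it has found a special scatterer.

As long as at most $CN$ scatterers are known, there are at most $CN$ flights, and each offers at most $CN$ special positions. Hence $j$ special scatterers appear with probability at most $(CN^2p)^j=(Cp^{4/5})^j$.

Call a stretch of between $h$ and $2h$ steps *regular* if, viewed on its own, it meets at most $4N$ scatterers, has at most $2d^2$ repeats, and meets at least $N/(4d)$ scatterers in its last $h$ steps. A stretch of $h$ distinct edges visits at least $h/(2d)$ vertices. Using binomial tail bounds and $j=2d$, we see that a given stretch of distinct edges is irregular with probability at most $Cp^d$. In the same way,
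$$P[\zeta\le h]\le Cp^{4/5}.\tag{6.4}$$

*Step 2: The bound on $A$.* Let $h\le n\le T_1$. Consider the event that

- $X_n=x$ and $\zeta\ge n$,
- the last $n\wedge2h$ steps are regular,
- $X_s\ne X_t$ whenever $0\le s\le t-h$ and $t<n$.

We show that it has probability at most $CT_1^2p^d$.

On this event, the last $h$ steps contain a run of $m=\lfloor\sqrt N\rfloor$ consecutive flights whose $m+1$ scatterers are visited only once during $[0,n]$. Fix the times at which the run starts and ends, and the last arrow of the path. Let $\gamma_1$ and $\gamma_2$ be the parts of the path before and after the run, together with their scatterers. The run shares a vertex with them, or with itself, only where two flights of the last $2h$ steps meet. This happens at most $CN^2$ times, and $(1-p)^{-CN^2}\le2$. So, if the flights of the run have lengths $l_1,\dots,l_m$, the probability of the whole configuration is at most
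$$2\,P[\gamma_1\text{ and }\gamma_2\text{ occur}]\ \frac p{2d-1}\prod_{i=1}^m\frac{p(1-p)^{l_i-1}}{2d-1}.$$

First sum over the runs, whose displacement is determined by $\gamma_1$ and $\gamma_2$. The sum is bounded by the probability that $m$ flights have this displacement, when their lengths are independent and geometric and their directions form a non-reversing chain. These flights use all $d$ axes, except with probability $Ce^{-cm}$. Given the directions, the coordinates are independent, and each coordinate that is used has atoms of size at most $p$. So the sum is at most $Cp^d$. The sum over $\gamma_1,\gamma_2$ is at most one, and the bound follows.

If the third condition fails, take a violating pair $s<t$ with $t$ minimal. By stationarity, the bound just proved applies to the stretch $[s,t]$, with $x=0$. Adding the probability that some stretch is irregular, we obtain
$$A(n)\le CT_1^4p^d\le T_1^{-\beta}\qquad(h\le n\le T_1),\tag{6.5}$$
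provided that $d>(K+1)(\beta+4)$. This gives Assumption 2.2(b) and, with (6.4), the claim about $\zeta$.

*Step 3: Marks.* With probability at least $cp^8$, the vertices $X_{-3},\dots,X_4$ are scatterers and
$$(\xi_{-3},\dots,\xi_3)=(u_d,\,u_{d-1},\,u_{d-2},\,u_1,\,u_{d-3},\,u_{d-4},\,u_{d-5}).$$
Explore $h$ further steps forward and $h$ further steps backward. As in Step 1, with conditional probability at least $1/2$ we find no special scatterer, and hence no repeat. We claim that $0$ is then an $h$-mark.

Condition (2.2) is clear if $-3\le s$ and $s'\le4$. Suppose $s'>4$. The flights containing $X_s$ and $X_{s'}$ run along at most two of the axes $d-3$, $d-4$, $d-5$. In a remaining one, each of the two points has the coordinate of a scatterer on its own side. These coordinates are different: they differ within the prescribed pattern, and every later value is new. Since this axis is not among the first $D$, (2.2) holds. The case $s<-3$ is symmetric.

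Thus $\pi(h)\ge cp^8$. By (2.3) and (6.5), $\pi(\lceil\eta^{-2}\rceil)\ge p^9\ge\eta^9$. $\square$

**7. Proving the main theorems.** In both models, Lemmas 2.3 and 2.4 give
$$P[\zeta<\infty]\le P[\zeta\le\eta^{-2}]+\sum_{n>\eta^{-2}}n^{-\beta}.\tag{7.1}$$
The right side is at most $C/d$ in the uniform model, and it tends to $0$ as $p\to0$ in the mirror model. In particular, we may assume that it is at most $1/2$.

It remains to prove diffusivity. From now on, constants may depend on $d$, $k$ and $p$, so that $A(n)\le Cn^{-\beta}$ for all $n$. Write $P^\infty=P[\,\cdot\mid\zeta=\infty]$. Under this law, $(\xi_t)_{t\in\mathbb Z}$ is stationary. The event $\{\zeta=\infty\}$ is determined by the infinite past, so freshness also holds under $P^\infty$, given that past.

LEMMA 7.1 (Coupling). *Given two independent pasts sampled from $P^\infty$, their futures $X,X'$ can be coupled so that*
$$X_{\sigma+n}-X_\sigma=X'_{\sigma'+n}-X'_{\sigma'}\qquad\text{for all }n\ge0,$$
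*for random times $\sigma,\sigma'$ with $E[(\sigma+\sigma')^2]<\infty$.*

PROOF. Let $Y$ be a trail in an independent environment, with $Y_0=0$ and $Y_1=u_1$. Write $P_Y$ for its law and $\zeta_Y$ for its period. Set $Z_t=\{X_s-X_t:s\le t\}$. If $\xi_t=u_1$, then $(X_{t+n}-X_t)_{n\ge1}$ evolves like $Y$ until it hits $Z_t$.

For independent $Y$ and $X$, the probability that $Y_n=X_{-i}$ and $n\le\zeta_Y$ is at most $C(n\vee i)^{-\beta}$. Therefore
$$P^\infty\otimes P_Y\big[Y_n=X_{-i}\text{ for some }1\le n\le\zeta_Y,\ i\ge0\text{ with }n\vee i\ge m\big]\le Cm^{2-\beta}.\tag{7.2}$$

Since $\inf_\ell\pi(\ell)>0$, there is a set of pasts of positive probability, with $\xi_0=u_1$, which $(Y_n)_{n\ge1}$ avoids with positive probability. By Lévy's zero–one law, there is an event $\mathcal Y$, depending on finitely many steps of $Y$, such that $P_Y[\mathcal Y]>0$ and
$$P^\infty\big[\xi_0=u_1,\ P_Y[Y\text{ hits }Z_0\mid\mathcal Y]\le1/5\big]>0.\tag{7.3}$$
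Call $t$ *ready* if $\xi_t=u_1$ and $P_Y[Y\text{ hits }Z_t\mid\mathcal Y]\le1/4$.

We first show that ready times are frequent. Let $\mathcal P$ be the property in (7.3), shifted to time $t$, with $Z_t$ replaced by its last $\ell$ points. It satisfies (3.2) for large $T$. By Lemma 3.2, some time in $[0,2T]$ has $\mathcal P$, except with $P^\infty$-probability $2e^{-T^{0.1}}$. By (7.2) and Markov's inequality, a given time has $\mathcal P$ without being ready with probability at most $C\ell^{2-\beta}$. Hence
$$P^\infty[\text{a given interval of }m\text{ times contains no ready time}]\le Cm^{-20}.\tag{7.4}$$

Now run each trail until its next ready time, say $t$ and $t'$. Then let both follow the same copy of $Y$ until it hits $Z_t\cup Z'_{t'}$. If it does, repeat the procedure. Each trail has the correct law, and each attempt lasts forever with conditional probability at least $P_Y[\mathcal Y]/2$.

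Fix $m$. By (7.2) and (7.4), the following holds for both trails and all $t\le3m^2$, except with probability $Cm^{-18}$. The interval $[t,t+m)$ contains a ready time, and $Y$ hits $Z_t$ at a time in $[m,\zeta_Y]$ with $P_Y$-probability at most $m^{-20}$. Considering the first $m$ attempts, we find that the starting times $\sigma,\sigma'$ of the successful attempt satisfy
$$P[\sigma\vee\sigma'>3m^2]\le(1-c)^m+Cm^{-18}.\qquad\square$$

PROOF OF THEOREM 1.2. The first assertion follows from (7.1). We show that $X$ is diffusive under $P^\infty$ in both models.

By Lemma 7.1, a shift-invariant event has the same conditional probability given either of two independent pasts. This probability is thus constant. Since invariant events are measurable with respect to the past, up to null sets, $(\xi_t)$ is ergodic.

Moreover, $|X_n-X'_n|\le2(\sigma+\sigma')$ in the coupling, and $E^\infty X'_n=0$ by symmetry. Averaging over the second past gives
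$$\sup_n\big\|E^\infty[X_n\mid\xi_s,s<0]\big\|_2<\infty.$$
The first result quoted in Section 2 now yields the invariance principle. The covariance is a multiple of the identity, by lattice symmetry. If it were zero, then $X_n=g_0-g_n$ would be tight, which contradicts $A(n)\to0$. $\square$

PROOF OF THEOREM 1.1. By Lemma 2.1(d), the walk never stops if its first trail is infinite. By (7.1), this has probability at least $1-C/d$.

On the event that it never stops, the walk runs through finitely many closed trails and then follows an infinite trail from one of the $\kappa$ arrows at $0$. The conditional law of that trail is absolutely continuous with respect to $P^\infty$. The second result quoted in Section 2 transfers the invariance principle to it, and the finite initial part does not affect the limit. $\square$

**8. Conclusion.** We end with comments on the scope of the method.

- The proof uses no formula for a mixing measure. Exchangeability enters through the representation by independent matchings. That $\tau$ is a bijection gives the capacity bound, and reversibility gives Lemma 5.2. Reinforcement schemes without these properties are not covered.
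- Lemma 2.3 is a criterion on a finite range of times. To extend Theorem 1.2 to intermediate densities, one would have to verify Assumption 2.2 there. We have done so only for small $p$ and for $p=1$.
- The dimension $d_1$ is very large, and we have not tried to optimize it. The argument needs self-approaches at long time lags to be rare, so it cannot reach $d=3$ or $d=4$. Delocalization in low dimensions $d\ge3$ is not settled here, and neither is the question whether the walk on $\mathbb Z^2$ stops almost surely.
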